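\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\csf}{csf}
\DeclareMathOperator{\asc}{asc}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\tr}{tr}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CT}{{\mathcal T}}
\newcommand{\IH}{I\!H}
\newcommand{\Sym}{{\mathrm{Sym}}}
\newcommand{\pr}{{\mathrm{pr}}}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\inv}{^{-1}}

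\begin{document}
\subjclass[2020]{Primary 14M15, 14P25; Secondary 20C08, 05E05}
\title[Positivity at $q=-1$]
{Positivity at $q=-1$ for subvarieties of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a closed subvariety of a full flag variety. We show that a
Dirac complex built from the intersection cohomology of $X$ is exact away
from the middle degree. This gives inequalities for the Betti numbers
which are stronger than unimodality, determines the sign of the
Poincar\'e polynomial at $q=-1$, and bounds the Euler characteristic of
the real locus. The same argument shows that the structure constants of
the Kazhdan--Lusztig basis of any finite Coxeter group remain nonnegative
at $q=-1$. For a regular semisimple Hessenberg variety, the Euler
characteristic of the real locus is, up to a sign depending only on the
dimension, the degree of a natural character of the Weyl group. In type A
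this character corresponds to a sum of Schur $P$-functions.
\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a connected complex reductive group with its split real
structure, $T$ a split maximal torus, and $B\supseteq T$ a Borel subgroup.
Write $\Phi\supseteq\Phi^+\supseteq\Pi$ for the roots, positive roots and
simple roots, $W$ for the Weyl group, and $\CB=G/B$ for the flag variety.
Let $V$ be the real span of the character lattice of $T$, equipped with a
$W$-invariant Euclidean inner product, and put $r=\dim V$.

Fix a regular element $s\in\mathfrak t(\R)$. Each lower order ideal $I$
of the poset $\Phi^+$ defines a regular semisimple Hessenberg variety
\[
X_I=\Bigl\{gB\in\CB\ \Bigm|\ \Ad(g\inv)s\in
\mathfrak b\oplus\bigoplus_{\alpha\in I}\mathfrak g_{-\alpha}\Bigr\}.
\]
These varieties, studied in \cite{dps}, interpolate between
$X_{\Phi^+}=\CB$ and the toric variety $X_\Pi=\CT_W$ of the fan of Weyl
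chambers. For $w\in W$, let $d_I(w)$ be the number of $\alpha\in I$ such
that $w(\alpha)$ is negative. The following facts are known (see also
\cite{dp}).

\begin{proposition}\label{cells}
\begin{enumerate}
\item $X_I$ is nonsingular and projective of pure dimension $|I|$. It has
no cohomology in odd degrees, and
$\sum_j\dim H^{2j}(X_I)\,q^j=\sum_{w\in W}q^{d_I(w)}$.
\item The compact manifold $X_I(\R)$ has Euler characteristic
\[
\chi(X_I(\R))=\sum_{w\in W}(-1)^{d_I(w)}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Part (i) is proved in \cite{dps}, by showing that the attracting set of
$wB$ under a regular dominant cocharacter is an affine space of dimension
$d_I(w)$. The real points of this set form the stable manifold of a
hyperbolic fixed point of a flow on $X_I(\R)$, so they form a cell
$\R^{d_I(w)}$. This gives (ii).
\end{proof}

Here and below, cohomology has complex coefficients. The group $W$ acts on
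$H^\bullet(X_I)$ by Tymoczko's dot action \cite{tymoczko}, which is
recalled in Section 3. For $I=\Pi$ it is induced by the action of $W$ on
$\CT_W$.

\begin{definition}\label{deftheta}
Let $\Theta_I=\sum_j(-1)^jH^{2j}(X_I)$. This is a generalised character
of $W$, of degree $\chi(X_I(\R))$.
\end{definition}

Henderson and Lehrer \cite{HL} computed the equivariant Euler
characteristic $\Lambda_W$ of $\CT_W(\R)$, and proved that it agrees with
$\Theta_\Pi$ on elements of odd order. They also found that $\Theta_\Pi$
vanishes on all elements of even order in type A, but not in type B$_2$.
The individual cohomology groups of $\CT_W(\R)$ were studied later, for
instance in \cite{henderson} and \cite{cck}. The sign of
$\chi(\CT_W(\R))$ is known as a case of the Charney--Davis inequality
\cite{lr}, and it also follows from $\gamma$-positivity, whose
equivariant form is discussed in \cite{athgamma}. Neither explanation
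applies to general $I$. Already for the flag variety of $GL_3$, the real
locus is not aspherical and the Poincar\'e polynomial is not
$\gamma$-positive.

We shall show that both the sign and the vanishing come from the quadratic
relation in the cohomology ring of $\CB$. This relation constrains every
subvariety of $\CB$, and the Hecke algebra as well. Put $q=v^2$ and
$[k]=v^{k-1}+v^{k-3}+\cdots+v^{1-k}$. Then $[2][k]$ is the Poincar\'e
polynomial of the dihedral group of order $2k$, centred at degree $0$.

\begin{definition}\label{defdihedral}
An element $f\in\Z[v,v\inv]$ is \emph{dihedrally positive} if
\[
f=m_0+\sum_{k\geq1}m_k\,[2][k]
\]
for some nonnegative integers $m_0,m_1,\dots$.
\end{definition}

The elements $1$ and $[2][k]$ form a $\Z$-basis of the Laurent polynomials
which are symmetric under $v\mapsto v\inv$. If $f=\sum_ja_jv^j$ is
symmetric, its coordinates in this basis are
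\begin{equation}\label{coordinates}
m_k=a_k-2a_{k+2}+2a_{k+4}-\cdots\qquad(k\geq0).
\end{equation}
In particular $m_0=f(\sqrt{-1})$. Since $[2][k]=[k+1]+[k-1]$, dihedral
positivity implies unimodality. It is strictly stronger, since no $[k]$
with $k\geq3$ is dihedrally positive.

The next two theorems are proved in Section 2.

\begin{theorem}\label{main}
Let $X$ be a complex projective variety of pure dimension $d$ which admits
a finite morphism to $\CB$, for example a closed subvariety. Put
$b_j=\dim\IH^j(X)$. Then $\sum_jb_{d+j}v^j$ is dihedrally positive.
Equivalently,
\[
b_j-2b_{j-2}+2b_{j-4}-2b_{j-6}+\cdots\geq0\qquad\text{for all }j\leq d.
\]
\end{theorem}
\noindent
The example of $\bbP^2$ shows that $\CB$ cannot be replaced by a partial
flag variety.

For an arbitrary Coxeter group $\mathsf W$ of finite rank, let $\{C'_w\}$
be the Kazhdan--Lusztig basis of the equal-parameter Hecke algebra over
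$\Z[v,v\inv]$. Thus $C'_uC'_u=[2]C'_u$ when $u$ is a simple reflection.
Write $C'_xC'_y=\sum_zh_{x,y,z}C'_z$.

\begin{theorem}\label{hecke}
Suppose that $\mathsf W$ is finite, or more generally that $x$ or $y$ lies
in a finite standard parabolic subgroup. Then $h_{x,y,z}$ is dihedrally
positive. In particular, the structure constants of the Kazhdan--Lusztig
basis of a finite Coxeter group specialise to nonnegative integers at
$v=\sqrt{-1}$.
\end{theorem}
\noindent
For these $x$ and $y$, this strengthens the unimodality theorem of Elias
and Williamson \cite{ew}. None of the generators in Definition
\ref{defdihedral} can be omitted, because $h_{w_0,w_0,w_0}=[2][k]$ for the
longest element $w_0$ of the dihedral group of order $2k$.

Section 3 takes the action of $W$ into account. Let $\Cl(V)$ be the
complex Clifford algebra of $V$, with relations $\xi^2=(\xi,\xi)$ for
$\xi\in V$.

\begin{theorem}\label{hess}
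Let $I$ be any lower order ideal of $\Phi^+$, and put $d=|I|$.
\begin{enumerate}
\item For each irreducible character $\psi$ of $W$, the graded
multiplicity $\sum_j\langle H^{d+j}(X_I),\psi\rangle\,v^j$ is dihedrally
positive.
\item If $d$ is odd then $\Theta_I=0$. If $d$ is even then
$(-1)^{d/2}\Theta_I$ is the character of a $W$-module (possibly zero), and
the direct sum of $2^r$ copies of this module extends to a module for
$\Cl(V)\rtimes W$. In particular, $(-1)^{d/2}\chi(X_I(\R))\geq0$.
\item $\Theta_I(w)=0$ whenever $w$ has the eigenvalue $-1$ on $V$.
\end{enumerate}
\end{theorem}
\noindent
Part (iii) is the form of the vanishing in \cite{HL} which holds in all
types. A permutation has the eigenvalue $-1$ exactly when its order is
even, whereas a Coxeter element of type B$_2$ has eigenvalues
$\pm\sqrt{-1}$.

In Section 4 we specialise to $G=GL_n$, where the Clifford action
leads to symmetric functions. An ideal $I$ is now the edge set of a
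natural unit interval graph on $\{1,\dots,n\}$. Its chromatic
quasisymmetric function \cite{sw} is
\[
\csf_I(q)=\sum_\kappa q^{\asc(\kappa)}x_{\kappa(1)}\cdots x_{\kappa(n)},
\]
where $\kappa$ runs over the proper colourings by positive integers, and
$\asc(\kappa)$ counts the edges $i<j$ with $\kappa(i)<\kappa(j)$. For
$w\in\Sym_n$, put $\ch(C'_w)=\sum_\lambda\chi^\lambda(C'_w)\,s_\lambda$,
where the $\chi^\lambda$ are the irreducible characters of the Hecke
algebra. Let $P_\lambda$ be the Schur $P$-function of a partition
$\lambda$ with distinct parts \cite[III.8]{macdonald}.

\begin{theorem}\label{typea}
Each of the following symmetric functions is a linear combination of the
$P_\lambda$ with nonnegative integer coefficients:
\begin{enumerate}
\item $(-1)^{d/2}\csf_I(-1)$, for any natural unit interval graph with an
even number $d$ of edges;
\item the specialisation of $\ch(C'_w)$ at $v=\sqrt{-1}$, for any
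$w\in\Sym_n$.
\end{enumerate}
\end{theorem}
\noindent
Haiman \cite{haiman} proved that $\chi^\lambda(C'_w)$ has nonnegative,
unimodal coefficients. Hikita \cite{hikita} proved that $\csf_I(q)$ is
$e$-positive for real $q>0$, and a coefficientwise version is announced in
\cite{openai}. These results do not determine signs at $q=-1$, where
$e$-positivity fails: for the path on three vertices,
$-\csf_I(-1)=e_2e_1-e_3=P_{(2,1)}$. We do not know a cancellation-free
rule for the coefficients in Theorem \ref{typea}, nor whether Theorem
\ref{hecke} holds for all $x$ and $y$ in an infinite Coxeter group.

\begin{remark}\label{credit}
All these theorems rest on one vanishing statement, Theorem
\ref{vanishing}, for a Dirac operator whose square is a Casimir element.
Such operators go back to Parthasarathy \cite{parthasarathy}, and were
introduced for graded affine Hecke algebras in \cite{bct}. The closest
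precedent known to us is the work of Ciubotaru and He \cite{ciubotaruhe},
who relate the cohomology of Springer fibres at $q=-1$ to spin
representations of $W$. Our source of positivity is different: the kernel
of the Dirac operator is isotropic for the Hodge--Riemann forms. The way
in which the Clifford action arises in Section 3 is familiar from the
theory of matrix factorisations of quadrics \cite{beh}.
\end{remark}

Section 5 returns to real loci. There we bound $\chi(X(\R))$ for an
arbitrary nonsingular real subvariety $X$ of $\CB$, and show that the
varieties $X_I$ attain the bound.

\section{Proof of Theorems \ref{main} and \ref{hecke}}

For the moment $V$ may be any Euclidean space of dimension $r$. Choose an
orthonormal basis $\xi_1,\dots,\xi_r$, and let
$\Omega=\xi_1^2+\cdots+\xi_r^2$ in the symmetric algebra of $V$. This
element is invariant under the orthogonal group of $V$.

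\begin{definition}\label{defmodule}
A \emph{$V$-module} is a finite-dimensional graded complex vector space
$A=\bigoplus_{j\in\Z}A^j$ on which $V$ acts linearly by commuting
operators of degree $2$. It is \emph{null} if $\Omega$ acts as zero. It is
\emph{polarisable} if there exist $\eta\in V$ and a Hermitian form
$\langle\ ,\ \rangle$ on $A$ with the following properties.
\begin{enumerate}
\item $\langle A^i,A^j\rangle=0$ unless $i+j=0$, and every element of $V$
is self-adjoint.
\item $\eta^k:A^{-k}\to A^k$ is an isomorphism for all $k\geq0$.
\item There are signs $\epsilon_k$ $(k\geq0)$, with
$\epsilon_{k+2}=-\epsilon_k$, such that
$\epsilon_k\langle a,\eta^ka\rangle>0$ for every nonzero $a$ in the
primitive subspace $A^{-k}_\pr=A^{-k}\cap\ker\eta^{k+1}$.
\end{enumerate}
\end{definition}

Let $S$ be the exterior algebra of $V\otimes\C$, with its standard
positive definite Hermitian form. For $\xi\in V$, let $c(\xi)$ be the sum
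of exterior multiplication by $\xi$ and its adjoint. The operators
$c(\xi)$ are self-adjoint, and
\[
c(\xi)c(\xi')+c(\xi')c(\xi)=2(\xi,\xi').
\]
For a $V$-module $A$, grade $A\otimes S$ by the first factor and define
\[
D=\sum_{i=1}^r\xi_i\otimes c(\xi_i):\ A^j\otimes S\to A^{j+2}\otimes S.
\]
The $\xi_i$ commute, while distinct $c(\xi_i)$ anticommute. Hence
\begin{equation}\label{dirac}
D^2=\Omega\otimes1,\qquad
D\,(1\otimes c(\xi))+(1\otimes c(\xi))\,D=2\xi\otimes1
\quad(\xi\in V).
\end{equation}
If $A$ is null, then $D$ is a differential. We write $H_D^j(A)$ for its
cohomology at $A^j\otimes S$.

\begin{theorem}\label{vanishing}
If $A$ is null and polarisable, then $H_D^j(A)=0$ for all $j\neq0$.
\end{theorem}
\begin{proof}
For $k\geq0$, consider the Hermitian form $\langle a,\eta^kb\rangle$ on
$A^{-k}$. The Lefschetz decomposition
\[
A^{-k}=\bigoplus_{j\geq0}\eta^jA_\pr^{-k-2j}
\]
is orthogonal for this form, and the $j$th summand is definite of sign
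$\epsilon_{k+2j}=(-1)^j\epsilon_k$. In particular $\langle\ ,\ \rangle$ is
nondegenerate. Let $U_k\subseteq A^{-k}$ be the sum of the summands with
$j$ even. Then the form is definite on $U_k$. The sum of the remaining
summands is $\eta U_{k+2}$, so
\begin{equation}\label{split}
\dim A^{-k}=\dim U_k+\dim U_{k+2}.
\end{equation}

Give $A\otimes S$ the tensor product form, for which $D$ is self-adjoint.
Abbreviate $\eta\otimes1$ to $\eta$ and $1\otimes c(\eta)$ to $c$. Suppose
that $k\geq1$, and that $a\in A^{-k}\otimes S$ satisfies $Da=0$. Since $D$
commutes with $\eta$, the second identity in \eqref{dirac} gives
\[
2\langle a,\eta^ka\rangle=\langle a,\eta^{k-1}(Dc+cD)a\rangle
=\langle Da,\eta^{k-1}ca\rangle=0.
\]
The form on $S$ is positive definite, so $\langle a,\eta^ka\rangle$ is
definite on $U_k\otimes S$. Therefore $D$ is injective on $U_k\otimes S$
for every $k\geq1$.

For such $k$, the two maps
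\[
A^{-k-2}\otimes S\xrightarrow{\ D\ }A^{-k}\otimes S
\xrightarrow{\ D\ }A^{-k+2}\otimes S
\]
thus have ranks at least $2^r\dim U_{k+2}$ and $2^r\dim U_k$ respectively.
By \eqref{split}, these numbers add up to the dimension of the middle
term. As $D^2=0$, it follows that $H_D^{-k}(A)=0$. Finally, $D$ is
self-adjoint for a nondegenerate form which pairs opposite degrees, so
$\dim H_D^k(A)=\dim H_D^{-k}(A)$.
\end{proof}

\begin{corollary}\label{positive}
Let $A$ be null and polarisable.
\begin{enumerate}
\item If $A'$ is a direct summand of the graded $V$-module $A$, then
$\sum_j(\dim A'^j)\,v^j$ is dihedrally positive.
\item If a group acts on $A$, preserving degrees and commuting with $V$,
then we have the identity of characters
\[
H_D^0(A)=2^r\sum_j(\sqrt{-1})^j\,A^j.
\]
\end{enumerate}
\end{corollary}
\begin{proof}
Theorem \ref{vanishing} and condition (ii) of Definition \ref{defmodule}
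both pass to direct summands. In particular
$f=\sum_j(\dim A'^j)\,v^j$ is symmetric. Let $\rho_j$ be the rank of
$D:A'^{j-1}\otimes S\to A'^{j+1}\otimes S$. Exactness in nonzero degrees
gives
\[
2^rf=\dim H_D^0(A')+[2]\sum_j\rho_jv^j,
\]
and hence $\rho_j=\rho_{-j}$. If $j\leq-2$, then $\eta$ is injective on
$A'^{j+1}\otimes S$. As $\eta$ preserves the image of $D$, we get
$\rho_j\leq\rho_{j+2}$. Therefore the coefficients in
\[
\sum_j\rho_jv^j=\sum_{k\geq1}(\rho_{1-k}-\rho_{-1-k})\,[k]
\]
are nonnegative, and $2^rf$ is dihedrally positive. The coordinates
\eqref{coordinates} of $f$ are integers, so (i) follows.

In (ii), the group acts on $A\otimes S$ through the first factor. The
complex is the direct sum of its parts in even and in odd degrees. Taking
the Euler characteristic of each part, we obtain
$2^r\sum_k(-1)^kA^{2k}=H_D^0(A)$ and $\sum_k(-1)^kA^{2k+1}=0$.
\end{proof}

Now let $V$ be as in Section 1. A character $\lambda$ of $T$ defines a
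line bundle $L_\lambda=G\times^B\C_\lambda$ on $\CB$, and
$\lambda\mapsto c_1(L_\lambda)$ extends to a linear map
$V\to H^2(\CB,\R)$. Hence $V$ acts on the intersection cohomology of any
variety which maps to $\CB$. By Corollary \ref{positive}(i), the next
result implies Theorem \ref{main}.

\begin{proposition}\label{geometric}
Let $X$ be as in Theorem \ref{main}. Then the $V$-module with components
$A^j=\IH^{d+j}(X)$ is null and polarisable.
\end{proposition}
\begin{proof}
By Borel's theorem, the homogeneous $W$-invariant polynomials of positive
degree map to zero in $H^\bullet(\CB)$. This applies to $\Omega$, so $A$
is null.

Choose $\eta$ such that $L_\eta$ is ample. Its pull-back under a finite
morphism is again ample. We use the Hodge theory of intersection
cohomology (\cite[Th\'eor\`eme 5.3.1]{saito}; see also \cite[\S2.2]{dcm}),
which is classical when $X$ is nonsingular. It says that $\IH^m(X)$ has a
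pure Hodge structure of weight $m$, and that first Chern classes of line
bundles act by real operators of type $(1,1)$. Moreover $\eta$ satisfies
the hard Lefschetz theorem, and
\[
(-1)^{m(m-1)/2}\,Q(Ca,\eta^{d-m}\bar a)>0
\]
for every nonzero primitive $a\in\IH^m(X)$ with $m\leq d$. Here $Q$ is the
intersection pairing, and $C$ is the Weil operator, which acts as
$(\sqrt{-1})^{p-p'}$ in bidegree $(p,p')$.

The form $\langle a,b\rangle=Q(Ca,\bar b)$ is Hermitian. The elements of
$V$ are real, commute with $C$ and are self-adjoint for $Q$, so they are
self-adjoint for $\langle\ ,\ \rangle$. The sign $(-1)^{m(m-1)/2}$ changes
when $m$ is replaced by $m-2$. Thus all the conditions of Definition
\ref{defmodule} hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
Let $\mathfrak h$ be the real realisation of $\mathsf W$ used in
\cite{ew}, and $R$ the symmetric algebra of $\mathfrak h^*$, with
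$\mathfrak h^*$ in degree $2$. Let $B_w$ be the indecomposable Soergel
bimodule whose class is $C'_w$. We need the following results about the
graded multiplicity space $H=H_z^\bullet(B_x\otimes_RB_y)$, whose graded
dimension is $h_{x,y,z}$.
\begin{itemize}
\item[(a)] A homogeneous bimodule endomorphism of $B_x\otimes_RB_y$
induces, functorially, an endomorphism of $H$ of the same degree. Left or
right multiplication by a homogeneous polynomial of positive degree
induces zero \cite[\S2.2]{ew}.
\item[(b)] The intersection form
$\langle b\otimes b',e\otimes e'\rangle=\langle\langle b,e\rangle
b',e'\rangle$ on $B_x\otimes_RB_y$ induces a nondegenerate graded
symmetric form on $H$ \cite[\S\S2.3--2.4]{ew}.
\item[(c)] Let $\eta\in\mathfrak h^*$ be dominant and regular. The
operator on $H$ induced by $b\otimes b'\mapsto b\eta\otimes b'$ satisfies
the hard Lefschetz theorem. The associated form on the primitive part of
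$H^{-k}$ is definite, of sign $(-1)^{(\ell(x)+\ell(y)-\ell(z)-k)/2}$
\cite[Theorem 3.3]{ew}.
\end{itemize}

Suppose that $x$ lies in the finite standard parabolic subgroup
$\mathsf W_J$. Take $V=\mathfrak h^*$, with a Euclidean inner product
invariant under $\mathsf W_J$. Let $\xi\in V$ act on $A=H\otimes\C$ through
$b\otimes b'\mapsto b\xi\otimes b'$. This operator is self-adjoint, since
the form on $B_x$ satisfies $\langle b\xi,e\rangle=\langle b,e\xi\rangle$.
By (a)--(c), $A$ is a polarisable $V$-module.

Up to a shift, $B_x$ is a summand of a tensor product of bimodules
$R\otimes_{R^u}R$ with $u\in J$. Each such $u$ fixes $\Omega$, so
$b\Omega=\Omega b$ for all $b\in B_x$. Thus the action of $\Omega$ on $A$
is induced by left multiplication, and it is zero by (a). So $A$ is null,
and Corollary \ref{positive}(i) applies. If instead $y\in\mathsf W_J$, we
move $\Omega$ across $B_y$ to the right.
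\end{proof}

\section{Proof of Theorem \ref{hess}}

In equivariant cohomology, the relation $\Omega=0$ deforms to an equality
of two sums of squares. This deformation makes a second Clifford algebra
act on $H_D^0(A)$. Let $R=\C[t_1,\dots,t_r]$ be the symmetric algebra of a
second copy of $V\otimes\C$, in which $t_i$ corresponds to $\xi_i$ and has
degree $2$. Let $\mathfrak m=(t_1,\dots,t_r)$. We need only work modulo
$\mathfrak m^3$.

\begin{proposition}\label{clifford}
Let $\Gamma$ be a group acting orthogonally on $V$, and hence on $R$. Let
$M$ be a graded free $R/\mathfrak m^3$-module of finite rank. Suppose that
$M$ carries commuting $R$-linear operators
$\tilde\xi_1,\dots,\tilde\xi_r$ of degree $2$, with
\[
\tilde\xi_1^{\,2}+\cdots+\tilde\xi_r^{\,2}=t_1^2+\cdots+t_r^2.
\]
Suppose also that $\Gamma$ acts on $M$, preserving degrees, semilinearly
over $R$, and commuting with each $\tilde\xi_i$. Then $A=M/\mathfrak mM$
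is a null $V$-module, with $\xi_i$ acting as $\tilde\xi_i$, and the action
of $\Gamma$ on $H_D^0(A)$ extends to $\Cl(V)\rtimes\Gamma$.
\end{proposition}
\begin{proof}
Reducing the displayed relation modulo $\mathfrak m$ shows that $A$ is
null. By lifting a homogeneous basis, identify $M$ with
$(R/\mathfrak m^3)\otimes A$. The operator
$\widetilde D=\sum_i\tilde\xi_i\otimes c(\xi_i)$ on $M\otimes S$ then has
an expansion
\[
\widetilde D=D+\sum_it_i\gamma_i+\sum_{i\leq j}t_it_j\beta_{ij},
\]
where $\gamma_i$ and $\beta_{ij}$ are endomorphisms of $A\otimes S$ of
degrees $0$ and $-2$. As in \eqref{dirac}, we have
$\widetilde D^2=\sum_it_i^2$. The linear terms of this equation say that
$D\gamma_i+\gamma_iD=0$, so each $\gamma_i$ acts on $H_D^0(A)$. The
quadratic terms say that
\begin{align*}
\gamma_i^2+D\beta_{ii}+\beta_{ii}D&=1,\\
\gamma_i\gamma_j+\gamma_j\gamma_i+D\beta_{ij}+\beta_{ij}D&=0\qquad(i<j).
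\end{align*}
Hence $\xi\mapsto\gamma(\xi)=\sum_i(\xi,\xi_i)\gamma_i$ defines an action
of $\Cl(V)$ on $H_D^0(A)$.

Let $g\in\Gamma$. There are endomorphisms $g_i$ of $A\otimes S$ such that
\[
g(1\otimes a)\equiv1\otimes ga+\sum_it_i\otimes g_ia\pmod{\mathfrak m^2}
\]
for all $a\in A\otimes S$. If $Da=0$, the linear terms of
$g\widetilde D(1\otimes a)=\widetilde Dg(1\otimes a)$ give
\[
\sum_ig(t_i)\otimes g\gamma_ia=\sum_it_i\otimes(\gamma_iga+Dg_ia).
\]
Pass to cohomology, and pair the first tensor factor with $g\xi$. The
result is $g\gamma(\xi)=\gamma(g\xi)g$ on $H_D^0(A)$, which is the
remaining relation of $\Cl(V)\rtimes\Gamma$.
\end{proof}

We now recall the dot action (\cite{tymoczko}; see \cite{ahmms} for
general $G$). The equivariant cohomology $H_T^\bullet(X_I)$ is a free
module over $R=H_T^\bullet(\mathrm{pt})$, and its quotient by
$\mathfrak m$ is $H^\bullet(X_I)$. Restriction to the fixed points
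identifies it with the ring of functions $\varphi:W\to R$ such that
\[
\varphi(u)\equiv\varphi(us_\alpha)\pmod{u(\alpha)}
\qquad\text{for all }u\in W,\ \alpha\in I.
\]
The group $W$ acts on this ring, semilinearly over $R$, by
$(w\cdot\varphi)(u)=w(\varphi(w\inv u))$. The dot action is the induced
action on $H^\bullet(X_I)$.

The class of $\xi_i$ in $H^2(X_I)$ has an equivariant lift $\tilde\xi_i$,
given by $\tilde\xi_i(u)=u(t_i)$. The formula for the action shows that
$W$ fixes each $\tilde\xi_i$. Also
\[
\sum_i\tilde\xi_i(u)^2=u\Bigl(\sum_it_i^2\Bigr)=\sum_it_i^2
\qquad\text{for every }u\in W.
\]
So Proposition \ref{clifford} applies to
$M=H_T^\bullet(X_I)/\mathfrak m^3H_T^\bullet(X_I)$ with $\Gamma=W$. After
shifting degrees by $d$, the resulting module $A$ is that of Proposition
\ref{geometric}.

Since $W$ commutes with $V$ on $A$, each isotypic component is a direct
summand of $A$. By Corollary \ref{positive}(i), $\psi(1)$ times the graded
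multiplicity of $\psi$ is dihedrally positive, and Theorem \ref{hess}(i)
follows. Corollary \ref{positive}(ii) gives
\begin{equation}\label{index}
H_D^0(A)=2^r\,(\sqrt{-1})^{-d}\,\Theta_I.
\end{equation}
If $d$ is odd then $A^0=0$, so $\Theta_I=0$. If $d$ is even, then
\eqref{index} shows that every irreducible character has nonnegative
multiplicity in $(-1)^{d/2}\Theta_I$. Together with Proposition
\ref{clifford}, this proves (ii).

Finally, suppose that $w\xi=-\xi$ for a unit vector $\xi\in V$. On
$H_D^0(A)$, the operator $\gamma(\xi)$ is invertible and anticommutes with
$w$. So $w$ is conjugate to $-w$ there, and has trace zero. By
\eqref{index}, this proves (iii).\qed

\section{Type A}

Take $G=GL_n$, so that $W=\Sym_n$ permutes an orthonormal basis of
$V=\R^n$. We also write $\ch$ for the Frobenius characteristic of a
representation. The algebra $\Cl(V)\rtimes\Sym_n$ is the Sergeev algebra,
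which is a superalgebra with $V$ odd and $\Sym_n$ even. Its simple
supermodules are indexed by the partitions $\lambda$ of $n$ with distinct
parts. The restriction to $\Sym_n$ of the one indexed by $\lambda$ has
characteristic $2^{\lceil\ell(\lambda)/2\rceil}P_\lambda$, where
$\ell(\lambda)$ is the number of parts (\cite{sergeev}; see \cite{ww}).

\begin{proposition}\label{schurp}
Let $\Theta$ be a generalised character of $\Sym_n$. Suppose that some
positive multiple of $\Theta$ is afforded by a module $N$ for
$\Cl(V)\rtimes\Sym_n$. Then $\ch\Theta$ is a linear combination of the
$P_\lambda$ with nonnegative integer coefficients.
\end{proposition}
\begin{proof}
Make $N\oplus N$ a supermodule, by letting even elements preserve the two
summands and odd elements interchange them. A composition series shows
that $\ch\Theta$ is a combination of the $P_\lambda$ with nonnegative
rational coefficients. Each $P_\lambda$ is the monomial symmetric function
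$m_\lambda$ plus an integral combination of the $m_\mu$ with $\mu<\lambda$
in dominance order. Since $\ch\Theta$ is an integral symmetric function,
the coefficients are integers.
\end{proof}

The Shareshian--Wachs conjecture, proved in \cite{bc} and \cite{gp},
states that
\[
\sum_j\ch H^{2j}(X_I)\,q^j=\omega\csf_I(q),
\]
where $\omega$ is the usual involution on symmetric functions. The
$P_\lambda$ are polynomials in the odd power sums, so $\omega$ fixes them.
Thus Theorem \ref{typea}(i) follows from Theorem \ref{hess}(ii) and
Proposition \ref{schurp}.

For Theorem \ref{typea}(ii), fix $w\in\Sym_n$. Let $T^\reg$ be the set of
invertible diagonal matrices with distinct eigenvalues. For $s\in T^\reg$,
the Lusztig variety
\[
Y_s=\{gB\in\CB\mid g\inv sg\in\overline{BwB}\}
\]
is closed, $T$-stable and of pure dimension $\ell(w)$. The permutation
matrices act on this family, so it descends to the variety
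$T^\reg/\Sym_n$ of regular semisimple classes. We use the following
theorem of Abreu and Nigro \cite{an}, which goes back to Lusztig's theory
of character sheaves. The monodromy action on $\IH^\bullet(Y_s)$ factors
through $\Sym_n$, and
\begin{equation}\label{lusztig}
\sum_j\ch\IH^{\ell(w)+j}(Y_s)\,v^j=\ch(C'_w).
\end{equation}
In particular $\IH^\bullet(Y_s)$ vanishes in odd degrees.

Let $A$ be the null polarisable module attached to $Y_s$ by Proposition
\ref{geometric}. By \eqref{lusztig}, Corollary \ref{positive}(ii) and
Proposition \ref{schurp}, the next result completes the proof of Theorem
\ref{typea}.

\begin{proposition}
For general $s$, the action of $\Sym_n$ on $A$ commutes with $V$, and its
action on $H_D^0(A)$ extends to $\Cl(V)\rtimes\Sym_n$.
\end{proposition}
\begin{proof}
We construct the module $M$ of Proposition \ref{clifford} from a
finite-dimensional approximation to the Borel construction. Let
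$Z=(\bbP^2)^n$, and let $\CE=\CE_1\oplus\cdots\oplus\CE_n$, where $\CE_i$
is the pull-back of $\mathcal O(1)$ from the $i$th factor. With
$t_i=c_1(\CE_i)$, we have $H^\bullet(Z)=R/(t_1^3,\dots,t_n^3)$.

The bundle $\CE$ has structure group $T$. Let $\widetilde Y_s\to Z$ be the
associated bundle with fibre $Y_s$, which is a closed subvariety of the
flag bundle of $\CE$. Let $\tilde\xi_1,\dots,\tilde\xi_n$ be the first
Chern classes of the successive quotients of the tautological flag. They
restrict to the $\xi_i$ on $Y_s$, and the Whitney formula gives
\[
\sum_i\tilde\xi_i^{\,2}=c_1(\CE)^2-2c_2(\CE)=\sum_it_i^2.
\]
The base $Z$ is simply connected, and both $H^\bullet(Z)$ and
$\IH^\bullet(Y_s)$ lie in even degrees. So the Leray spectral sequence
degenerates, and $\IH^\bullet(\widetilde Y_s)$ is a free
$H^\bullet(Z)$-module whose quotient by $\mathfrak m$ is
$\IH^\bullet(Y_s)$. Let $M$ be its quotient by $\mathfrak m^3$, with
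degrees shifted by $\ell(w)$.

The group $\Sym_n$ acts compatibly on $Z$, $\CE$ and $T^\reg$. Hence the
family $\widetilde Y_s$ also descends to $T^\reg/\Sym_n$. Over some dense
Zariski open subset $U$, the groups $\IH^\bullet(\widetilde Y_s)$ form a
local system. Take $s$ lying over $U$. Then $\Gamma=\pi_1(U)$ acts on $M$,
and $\Gamma$ surjects onto $\Sym_n$ because the preimage of $U$ in
$T^\reg$ is connected.

The monodromy permutes the classes $t_i$ through this surjection, so it is
semilinear over $R$. It commutes with the $\tilde\xi_i$, because the
tautological line bundles are defined on the whole descended family.
Restriction to a point of the small diagonal of $Z$, which is fixed by
$\Sym_n$, shows that the induced action on $M/\mathfrak mM=A$ is the
monodromy action in \eqref{lusztig}. By Proposition \ref{clifford},
$\Cl(V)\rtimes\Gamma$ acts on $H_D^0(A)$. The kernel of $\Gamma\to\Sym_n$
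acts trivially on $A$, so this action factors through
$\Cl(V)\rtimes\Sym_n$.
\end{proof}

\begin{remark}
The fact that $\csf_I(-1)$ lies in the span of the $P_\lambda$ can also be
read off from its power sum expansion (\cite{sw}, \cite{athpower}). The
positivity appears only after cancellation. For example, take $n=6$ and
the edges $12,23,34,35,45,56$. There is no independent set of size $4$,
so only $P_{(3,2,1)}$ can occur. The coefficient of $x_1^3x_2^2x_3$ in
$\csf_I(q)$ is $q^2+3q^3+q^4$. Hence $-\csf_I(-1)=P_{(3,2,1)}$, and
$\chi(X_I(\R))=-16$.
\end{remark}

\section{Comparison of $X(\R)$ and $X$}

For a general real variety, $\chi(X(\R))$ is not determined by the
cohomology of $X$, and one looks for inequalities instead. If $X$ is
nonsingular, projective and connected of dimension $2m$, the generalised
Petrovskii inequality of Kharlamov \cite{kharlamov} states that
\[
|\chi(X(\R))-1|\leq h^{m,m}(X)-1.
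\]
Inside a flag variety, the lower Hodge numbers improve this bound. Recall
that $\CB$ carries its split real structure.

\begin{theorem}\label{real}
Let $X$ be a nonsingular projective variety over $\R$, of pure dimension
$2m$, with a finite morphism to $\CB$ defined over $\R$. Then
\[
|\chi(X(\R))|\leq h^{m,m}-2h^{m-1,m-1}+2h^{m-2,m-2}-\cdots.
\]
If complex conjugation $\sigma$ acts as $(-1)^p$ on $H^{p,p}(X)$ for all
$p$, then $(-1)^m\chi(X(\R))$ equals the right-hand side.
\end{theorem}
\begin{proof}
The Euler characteristic of $X(\R)$ is the Lefschetz number of the
involution $\sigma$. The $\C$-linear map $\sigma^*$ interchanges
$H^{p,p'}(X)$ and $H^{p',p}(X)$, so
\[
\chi(X(\R))=\sum_p\tr(\sigma^*,H^{p,p}(X)).
\]
The line bundles $L_\lambda$ are defined over $\R$, so $\sigma^*$ negates
their first Chern classes. Hence the involution of
$\bigoplus_pH^{p,p}(X)$ which acts as $(-1)^p\sigma^*$ on $H^{p,p}(X)$
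commutes with $V$. Its two eigenspaces $\bigoplus_pH_\pm^{p,p}$ are
therefore direct summands of the $V$-module in Proposition
\ref{geometric}. Evaluating Corollary \ref{positive}(i) at $v=\sqrt{-1}$,
we find that
\[
e_\pm=\sum_p(-1)^{p-m}\dim H_\pm^{p,p}\geq0.
\]
Now $e_+-e_-=(-1)^m\chi(X(\R))$. Since $h^{p,p}=h^{2m-p,2m-p}$, the sum
$e_++e_-$ is the right-hand side of the stated inequality. This proves the
inequality, and under the further hypothesis we have $e_-=0$.
\end{proof}

The further hypothesis is the condition on $\sigma$ used for toric
varieties in \cite[\S4]{HL}. It holds for the following class, which
contains the $X_I$ and all nonsingular Richardson varieties.

\begin{corollary}\label{stable}
Let $X\subseteq\CB$ be a nonsingular closed $T$-stable subvariety of pure
dimension $2m$, defined over $\R$. Then $\chi(X(\R))$ equals the signature
of $X$, and $(-1)^m\chi(X(\R))\geq0$.
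\end{corollary}
\begin{proof}
A regular cocharacter of $T$ has finitely many fixed points on $X$, all of
them real. Its attracting sets are $\sigma$-stable affine cells, and the
classes of their closures form a basis of $H^\bullet(X)$. The class of a
$\sigma$-stable subvariety of codimension $p$ has type $(p,p)$, and
$\sigma^*$ multiplies it by $(-1)^p$. So Theorem \ref{real} gives the
inequality, and shows that $\chi(X(\R))=\sum_p(-1)^ph^{p,p}$. By the Hodge
index theorem, this sum is the signature.
\end{proof}

The split real structure is needed in Theorem \ref{real}. The quadric
$\bbP^1\times\bbP^1$ is a flag variety for which the right-hand side is
zero, but it has a non-split real form whose real locus is a sphere.

\end{document}
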